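\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\A{{\mathscr A}}
\def\AA{{\mathbb A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}
\numberwithin{equation}{section}

\title{Structure and continuity of area-contracting planar attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the attractor of every $C^2$ area-contracting embedding of a disc is the closure of the union of the unstable sets of its periodic points. No hyperbolicity, genericity or smallness of the Jacobian is assumed. It follows that the attractor is continuous in the Hausdorff metric under all uniformly small perturbations, autonomous or not, provided that the periodic points of each period are isolated and none is a saddle-node. For analytic families of periodically forced dissipative planar systems with negative divergence, the pullback and uniform attractors were known to be continuous at a residual set of parameters. We show that they are continuous almost everywhere, with only countably many exceptions when there is one parameter. This applies to the forced Duffing equation throughout its parameter range. In higher dimension we give an analytic family whose attractor is discontinuous at almost every parameter.
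\end{abstract}

\section{Introduction}

A global attractor describes a physical system reliably only if small errors in the equations change it by a small amount. Under mild conditions an attractor cannot suddenly grow: it is upper semicontinuous. It can, however, suddenly collapse. The general theorems that exclude collapse assume that the unperturbed attractor is the closure of a union of unstable manifolds of hyperbolic solutions; see Hale and Raugel \cite{HR}, Stuart and Humphries \cite{SH} and Carvalho, Langa and Robinson \cite{CLR}. This can be checked for gradient systems, but seldom for chaotic ones.

Babin and Pilyugin \cite{BP} and Hoang, Olson and Robinson \cite{HOR1} avoided the structural assumption by using Baire category, and obtained continuity at a residual set of parameters. In \cite{HOR2} this was extended to pullback and uniform attractors. The category argument does not identify any point of continuity, and a residual set may have measure zero. One would like to know what makes an attractor collapse, and how often this happens.

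We address these questions for area-contracting planar systems, the class that includes the damped, periodically forced oscillators whose attractors were introduced by Levinson \cite{Le}. Let $D\subset\R^2$ be a closed topological disc, and suppose that
\begin{itemize}
\item[(D1)] $f$ is a $C^2$ diffeomorphism from a neighborhood of $D$ onto its image, and $f(D)\subset\inter D$; and
\item[(D2)] $|\det Df|<1$ on the attractor $\A=\bigcap_{n\ge0}f^n(D)$.
\end{itemize}
The \emph{unstable set} of a periodic point $p\in\A$, hyperbolic or not, is
$$
W^u(p)=\{y\in\A:\ |f^{-n}(y)-f^{-n}(p)|\to0\ \text{as}\ n\to\infty\}.
$$

\begin{theorem}\label{main}
Under assumptions {\rm(D1)} and {\rm(D2)},
$$
\A=\overline{\bigcup_{p\ \mathrm{periodic}}W^u(p)}.
$$
\end{theorem}

Section~\ref{prelim} collects the facts that we need about prime ends and Lyapunov exponents. It is enough to treat the points of $\A$ that are accessible from outside, and the argument depends on their rotation number. Section~\ref{rational} treats the rational case. In the irrational case the difficulty comes from invariant measures with a zero exponent, whose stable manifolds are not known in advance to separate the disc. Section~\ref{neutral} overcomes this by applying area contraction on a sequence of shrinking scales, and Section~\ref{irrational} completes the proof.

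The continuity results are in Section~\ref{cont}. Theorem~\ref{robust} shows that, when the periodic points of each period are isolated, the attractor can collapse only through the disappearance of a saddle-node orbit. In particular it is continuous whenever all periodic orbits are hyperbolic, whatever homoclinic tangencies or non-hyperbolic measures are present. Theorems~\ref{analytic} and~\ref{ode} show that in analytic families the discontinuities lie in countably many submanifolds of positive codimension. Section~\ref{apps} applies this to the Duffing equation and the H\'enon map, and shows that in higher dimension the residual set of \cite{HOR1,HOR2} can be null.

We note that attractors have been identified with closures of unstable manifolds for certain maps close to one-dimensional ones; see Benedicks and Carleson \cite{BC}, and Kucharski \cite{Ku} for recent work in that regime. The closest general result is due to Crovisier and Pujals \cite{CP}, who showed that periodic points approximate the support of every invariant measure when stable manifolds separate the disc. They verified this hypothesis for H\'enon maps with Jacobian of modulus less than $1/4$; see also \cite{CPT}. We borrow their use of stable manifolds as cuts, but we do not assume their hypothesis, and Theorem~\ref{main} concerns the whole attractor, wandering points included. Section~\ref{rational} follows ideas of Cartwright and Littlewood \cite{CL} and of Alligood and Yorke \cite{AY}, who studied accessible hyperbolic saddles. Lemma~\ref{aperiodic} adapts the translation-arc method of Koropecki, Le Calvez and Nassiri \cite{KLN}; see also \cite{KP}. Theorem~\ref{robust} is a real counterpart of Douady's theorem \cite{Do} that filled Julia sets vary continuously in the absence of parabolic cycles.

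\section{Preliminaries}\label{prelim}

Write $\Delta$ for the Hausdorff distance, $|U|$ for area, and
$$
L=\overline{\bigcup_{p\ \mathrm{periodic}}W^u(p)}\subseteq\A .
$$
The set $L$ is compact and invariant. Neither $\A$ nor $L$ changes if we replace $f$ by an iterate, or $D$ by a smaller disc that contains $\A$ and satisfies (D1). Until the end of Section~\ref{irrational} we therefore assume that $\partial D$ is smooth and that $0<\det Df\le e^{-1}$ on $D$. We extend $f|_D$ to a $C^2$ diffeomorphism of the sphere fixing $\infty$, and consider only periodic points and invariant probability measures in $\A$. We have
\begin{equation}\label{area}
|f^n(U)|\le e^{-n}|U|\qquad\text{for measurable } U\subseteq D.
\end{equation}
In particular, no non-empty open $U\subseteq D$ satisfies $U\subseteq f^n(U)$ with $n\ge1$. The attractor is a non-separating continuum of zero area, and we may assume that it is not a point.

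\begin{lemma}\label{sep}
Let $E$ be a closed topological disc, and let $c$ be an arc whose endpoints lie outside $E$. Suppose that a path $\sigma\subset E$, with ends off $c$, has non-zero algebraic intersection number with $c$. Then every connected subset of $E$ that contains the ends of $\sigma$ meets $c$.
\end{lemma}

\begin{proof}
Let $\zeta_\pm$ be the endpoints of $c$. The argument of $(\zeta-\zeta_+)/(\zeta-\zeta_-)$ has a continuous branch on $E$ and another on the complement of $c$. Their difference is locally constant on $E\setminus c$ and takes different values at the two ends of $\sigma$.
\end{proof}

We next recall some facts about prime ends; see \cite[Chapter 2]{Po} and \cite{KLN}. The complement $\Omega$ of $\A$ in the sphere is an open disc with boundary $\A$. Adding the circle of prime ends makes it a closed disc, to which $f$ extends. Let $\rho$ be the rotation number of $f$ on this circle.

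A \emph{ray} is an arc from $\infty$ that lies in $\Omega$ except for its last point $x\in\A$. Such points $x$ are called \emph{accessible}, and they are dense in $\A$. A ray determines a prime end, and this prime end determines $x$. Rays that are disjoint in $\Omega\setminus\{\infty\}$ have the same cyclic order at $\infty$ as their prime ends.

A \emph{crosscut} is an open arc $c\subset\Omega\cap D$ whose two ends converge to points of $\A$, possibly the same point. It divides $\Omega$ into two components. The one that does not contain $\infty$ is denoted by $U(c)$; it lies in $D$, and we say that its points are \emph{hidden} by $c$. Let $I(c)$ be the open arc of prime ends adjacent to $U(c)$. Every prime end belongs to $I(c_k)$ for some crosscuts with $\diam c_k\to0$, and for any such sequence the sets $U(c_k)$ shrink to that prime end.

Suppose that $\Gamma\subset D$ is an arc with ends in $\A$, or a Jordan curve meeting $\A$. The components of $\Gamma\cap\Omega$ form a locally finite family of crosscuts. One of them is \emph{exposed} if no other hides it, or equivalently if it can be reached from $\infty$ within $\Omega\setminus\Gamma$. Each of the remaining ones is hidden by an exposed one.

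If a periodic point $p$ of period $q$ is not a hyperbolic sink, then the eigenvalues of $F=f^{2q}$ at $p$ satisfy $0<\lambda_s<1\le\lambda_u$. By the Hartman--Grobman theorem or the reduction principle \cite[Section 5.1]{Kuz}, there are continuous local coordinates centered at $p$ in which
\begin{equation}\label{model}
F(u,s)=(\varphi(u),s/2),
\end{equation}
where $\varphi$ is an increasing homeomorphism. A half of the $u$-axis is \emph{repelling} if $|\varphi(u)|>|u|$ for all small $u\ne0$ on it. Near $p$, a repelling half-axis lies in $W^u(p)$.

We finish with two standard consequences of Pesin theory \cite{BaP,Ka}. The top Lyapunov exponent of a non-atomic ergodic measure is non-negative, so its other exponent is at most $-1$. We call such a measure \emph{neutral} if its top exponent is zero. Almost every $z$ has a stable manifold $W^s(z)$. This is an injectively immersed line, consisting of the points whose orbits approach that of $z$ exponentially. Its compact subarcs $C$ satisfy
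\begin{equation}\label{shrink}
\diam f^n(C)=O(e^{-n/2}).
\end{equation}

Fix $\eps=1/100$. For a neutral measure, a set of full measure is covered by countably many compact sets $K$, called \emph{blocks}, with the following property. There is $r>0$ such that, with $r_n=re^{-\eps n}$, each $z\in K$ has charts $\Phi_n\colon[-2r_n,2r_n]^2\to D$, $n\ge0$, satisfying
\begin{equation}\label{chart1}
\Phi_n(0)=f^n(z),\qquad r_n|v-v'|\le|\Phi_n(v)-\Phi_n(v')|\le|v-v'|.
\end{equation}
Moreover, for $|u|,|s|\le r_n$ the point $(u',s')=\Phi_{n+1}^{-1}f\Phi_n(u,s)$ satisfies
\begin{equation}\label{chart2}
uu'\ge0,\qquad e^{-\eps}|u|\le|u'|\le e^{\eps}|u|,\qquad |s'|\le\tfrac12\max(|u|,|s|).
\end{equation}
These are Lyapunov charts in which the stable manifolds have been straightened. The local stable manifold $W^s_{\rm loc}(z)=\Phi_0(\{0\}\times[-r,r])$ is a $C^1$ arc that depends continuously on $z\in K$. Compact subsets of blocks are again blocks.

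Near any point of $K$ these arcs are disjoint or coincide, so they are linearly ordered. Each has measure zero, since the measure is non-atomic. Hence almost every $z\in K$ is \emph{two-sided}: each neighborhood of $z$ meets $K$ in positive measure on both sides of $W^s_{\rm loc}(z)$.

\begin{lemma}[Katok \cite{Ka}]\label{katok}
Let $\mu$ be a non-atomic ergodic measure, for $f$ or an iterate, with a positive exponent. Then $\mu$-almost every point lies in arbitrarily small open rectangles whose sides are arcs of stable and unstable manifolds of periodic saddles.
\end{lemma}

Indeed, almost every point of a hyperbolic Pesin block is two-sided for both its stable and its unstable manifold. By Katok's closing lemma, the local manifolds of typical neighboring points are limits of local manifolds of periodic saddles.

\section{Attractors with rational rotation number}\label{rational}

\begin{proposition}\label{ratprop}
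If $\rho$ is rational, then every accessible point belongs to $W^u(p)$ for some periodic point $p$.
\end{proposition}

\begin{proof}
Let $R$ be a ray landing at a non-periodic point $x$, and let $e$ be its prime end. Choose an iterate $F$ of $f$ that has fixed prime ends. Then $F^{-n}(e)$ converges monotonically to a fixed prime end $e_*\ne e$. If $c$ is a crosscut with $e_*\in I(c)$, then $F^{-n}(e)\in I(c)$ for large $n$, and so
\begin{equation}\label{trap}
F(U(c))\subseteq U(c)\qquad\text{implies that}\qquad e\in I(c).
\end{equation}
If $c$ is also small, then $e\notin I(c)$. The sets $U(c)$ and $F^{-1}(U(c))$ overlap, and by \eqref{trap} and \eqref{area} neither contains the other. Therefore
\begin{equation}\label{crosses}
F^{-1}(c)\ \text{meets both components of}\ \Omega\setminus c.
\end{equation}

Take a sequence of such crosscuts converging to a point $p$. By \eqref{crosses}, $F(p)=p$, and hence $p\neq x$. Let $N_k$ be closed Jordan neighborhoods shrinking to $p$. Some crosscut $c_k\subset\partial N_k$ hides a member of the sequence. Thus $e_*\in I(c_k)$, and \eqref{crosses} holds for $c_k$ when $k$ is large. It follows that $p$ is not a hyperbolic sink, since otherwise we could arrange that $F(N_k)\subset\inter N_k$.

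Replace $F$ by $F^2$ and use the coordinates \eqref{model} on a neighborhood of $p$ disjoint from $R$. Take $N_k=[u_k^-,u_k^+]\times[-h_k,h_k]$, choosing $u_k^\pm$ so that $|\varphi(u_k^\pm)|\le|u_k^\pm|$ whenever the corresponding half-axis is not repelling. Up to reflections in the axes, $c_k$ and $F^{-1}(c_k)$ can meet in only two ways.
\begin{itemize}
\item[(a)] The right half-axis is repelling, and they cross at $(\varphi^{-1}(u_k^+),h_k)$. Since $(u_k^+,0)\in\A$, the crosscut $c_k$ then contains the arc $\sigma_k$ that runs from the crossing point around the corner to $(u_k^+,h_k/2)$, and it ends on the upper half of the right side. We say that this end \emph{turns a corner}.
\item[(b)] We have $\varphi(u_k^+)=u_k^+$, and they meet on the upper half of the right side. Then $c_k$ contains a segment from some $(u_k^+,s)$ to $(u_k^+,s/2)$. The iterates of this segment lie in $\Omega$, so the two arcs share a terminal segment, which defines a fixed prime end.
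\end{itemize}
Intersections of type (b) do not disconnect $F^{-1}(c_k)$. By \eqref{crosses}, at least one end of $c_k$ turns a corner. Passing to a subsequence, we may assume that all the $c_k$ turn the same corners.

\emph{Claim.} If the $c_k$ turn the corner in an open quadrant $Q$, then $\A\cap Q$ does not accumulate at $p$.

Suppose otherwise, with $Q=\{u>0,\ s>0\}$. The iterates of $\sigma_k$ form a staircase in $\Omega$, with vertical steps
$$
\{\varphi^{-j}(u_k^+)\}\times[2^{j-1}h_k,2^jh_k].
$$
Fix $a\in\A\cap Q$ near $p$. For large $k$ it lies in a strip $2^{j-1}h_k\le s<2^jh_k$ with $j\ge3$, to the right of the vertical step. Any point of $\A\cap Q\cap\inter N_k$ has a backward iterate $a'$ in the same strip, to the left of the step. Join $a'$ to $a$ by an arc in the strip that crosses the step once, at a point $y$, and otherwise avoids the staircase. Let $d$ be the crosscut through $y$ contained in this arc. It is disjoint from $F(d)$.

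The staircase descends through $y$ from one component $\Omega^-$ of $\Omega\setminus d$ into the other, $\Omega^+$, and then reaches $F(d)$ from $F(\Omega^-)$. Hence $F(\Omega^+)\subseteq\Omega^+$ and $\Omega^-\subseteq F(\Omega^-)$. By \eqref{area}, $\Omega^+=U(d)$. The staircase continues to $c_k$ without meeting $d$ again, so $d$ hides $c_k$ and $e_*\in I(d)$. Now \eqref{trap} gives $e\in I(d)$. This is impossible, because $R$ does not meet $d$. The Claim follows.

For large $k$, then, an end of $c_k$ that turns a corner lands on the $u$-axis. The corresponding set $Q\cap\inter N_k$ lies in $\Omega$. It is hidden by $c_k$, because it meets $c_j$ for all large $j$.

Let $e'$ be the end of $I(c_k)$ that lies between $e_*$ and $e$, on the side from which $F^{-n}(e)$ converges. It is not fixed, and $F^{-1}(e')\in I(c_k)$. Thus $F^{-1}(c_k)$ is hidden near its end $F^{-1}(e')$. If the end $e'$ did not turn a corner, the two arcs would meet only at one crossing, of type (a), belonging to the other end. Beyond that crossing $F^{-1}(c_k)$ lies in $Q\cap\inter N_k$ and is hidden too, contrary to \eqref{crosses}.

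So $e'$ turns a corner, say the upper right one. The points $(u,0)$ with $0<u\le u_k^+$, approached from $Q$, give an arc of non-fixed prime ends containing all the $F^{-n}(e')$. This arc contains $F^{-n}(e)$ for large $n$. Hence $F^{-n}(x)$ lies on a repelling half-axis, and $x\in W^u(p)$.
\end{proof}

\section{Measures with a zero exponent}\label{neutral}

Throughout this section $\nu$ is a neutral measure. If $z$ belongs to a block, we say that a set \emph{$\delta$-straddles} $z$ if it has points in $B(z,\delta)$ on both sides of $W^s_{\rm loc}(z)$. A connected set can straddle $z$ without meeting the local stable manifold, by passing around one of its ends. The next lemma shows that area contraction nevertheless ties such a set to the orbit of $z$.

\begin{lemma}\label{key}
For every block $K$ there are $\delta>0$ and $n_0\ge1$ with the following property. If a connected set $C\subseteq D$ $\delta$-straddles a point $z\in K$, then
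\begin{itemize}
\item[\rm(i)] $\dist(f^n(z),f^n(C))\le2r_n$ for $n=n_0,2n_0,4n_0,\dots$; and
\item[\rm(ii)] $C$ does not satisfy \eqref{shrink}.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the statement
$$
({\rm H}_n)\qquad f^n(C)\ \text{contains points}\ \Phi_n(u^\pm,s^\pm)\ \text{with}\ 0<\pm u^\pm\le e^{-n/4}\ \text{and}\ |s^\pm|\le r_n.
$$
Choose $n_0$ so that for $n\ge n_0$
\begin{equation}\label{n0}
e^{-n/4+\eps n}\le r_{2n}\qquad\text{and}\qquad \tfrac13e^{-n/2}r_{2n}^3>e^{-n}|D|.
\end{equation}
If $\delta$ is small enough then $({\rm H}_{n_0})$ holds, by \eqref{chart2}. We show that $({\rm H}_n)$ implies $({\rm H}_{2n})$ for $n\ge n_0$.

Let $\sigma\subset D$ be the segment, in the chart $\Phi_n$, that joins the two points in $({\rm H}_n)$. By \eqref{chart2} and \eqref{n0} it stays in the charts for the next $n$ steps. In the chart $\Phi_{2n}$, the path $f^n(\sigma)$ runs from $u<0$ to $u>0$ within the strip $|s|<\frac23r_{2n}$. If its right end has $u\le e^{-n/2}$, then this end is the right-hand point required in $({\rm H}_{2n})$. Otherwise consider the two rectangles
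$$
0<u<e^{-n/2},\qquad \tfrac23r_{2n}<\pm s<r_{2n}.
$$
By \eqref{chart1}, \eqref{n0} and \eqref{area}, the image of each under $\Phi_{2n}$ has larger area than $f^n(D)$. Each image therefore contains a point outside $f^n(D)$. The segment $c$ joining these two points in the chart has intersection number $\pm1$ with $f^n(\sigma)$. Both $f^n(\sigma)$ and $f^{2n}(C)$ lie in the disc $f^n(D)$, so $f^{2n}(C)$ meets $c$ by Lemma~\ref{sep}. This gives the right-hand point, and the left-hand point is found in the same way. Thus $({\rm H}_n)$ holds for all $n=2^kn_0$, and (i) follows.

Now suppose that $C$ satisfies \eqref{shrink}, and take $n=2^kn_0$ large. Then $f^{n+1}(C)$ lies in the chart $\Phi_{n+1}$ and, being connected, contains a point with $u=0$ and $|s|\le\frac23r_{n+1}$. The orbit of this point stays in $u=0$, $|s|\le\frac23r_j$. By \eqref{shrink} and \eqref{chart1}, all the later images $f^j(C)$ stay in the charts, and on them $|u|=O(e^{-j/2+\eps j})$. But by \eqref{chart2} the $u$-coordinate of the right-hand point decays no faster than $e^{-\eps j}$. This contradiction proves (ii).
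\end{proof}

We say that $\nu$ is \emph{reached} if, for some periodic saddle $p$, the set of $z$ with $W^s(z)\cap W^u(p)\ne\emptyset$ has positive measure. Note that there are only countably many periodic saddles. The \emph{branches} of $W^s(z)$ are its two closed half-lines starting at $z$.

\begin{lemma}\label{hair}
Either $\nu$ is reached, or for almost every $z$ neither branch of $W^s(z)$ is contained in $\A$.
\end{lemma}

\begin{proof}
Let $J(z)$ be the union of the branches contained in $\A$. By ergodicity we may suppose that $J(z)\ne\emptyset$ almost everywhere. Let $E(z)$ be the intersection of the sets $\overline{J(z)\setminus C}$ over all compact subarcs $C$ of $W^s(z)$. These non-empty compact sets depend measurably on $z$, and $f(E(z))=E(f(z))$.

There is an ergodic measure for $f\times f$, with first marginal $\nu$, carried by the pairs $(z,y)$ with $y\in E(z)$. To obtain it, lift $\nu$ to the graph of a measurable selection, average its iterates, and take an ergodic component of a limit. The condition $y\in E(z)$ survives the limit by Lusin's theorem, because the first marginal is fixed. Let $\mu$ be the second marginal. There are three cases.

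\emph{Suppose that $\mu$ is neutral.} For almost every $(z,y)$, the point $y$ is a two-sided point of a block of $\mu$. Assume that $J(z)$ contains a point $\zeta$ close to $y$ but off $W^s_{\rm loc}(y)$. Choose $y'$ in the block, on the same side as $\zeta$ and so near $y$ that $W^s_{\rm loc}(y')$ passes between $y$ and $\zeta$. Since $J(z)$ accumulates at $y$, a compact subarc of $J(z)$ straddles $y'$. This contradicts Lemma~\ref{key}(ii). Hence all points of $J(z)$ near $y$ lie on $W^s_{\rm loc}(y)$. It follows that $|f^n(y)-f^n(z)|\to0$, and so $y=z$ almost surely by invariance. But then all points of $J(z)$ near $z$ lie on the compact subarc $W^s_{\rm loc}(z)$, contrary to $z\in E(z)$.

\emph{Suppose that $\mu$ is atomic.} Then there are a point $p$ and a block $K$ of positive measure such that $p\in\overline{J(z)}$ for all $z\in K$. We may assume that $\diam K<\delta$, with $\delta$ as in Lemma~\ref{key}. Choose typical $z_1,z_2\in K$ such that the part $K'$ of $K$ strictly between their local stable manifolds has positive measure. The set $\overline{J(z_1)}\cup\overline{J(z_2)}$ is connected and straddles each point of $K'$. By Lemma~\ref{key}(i), for $n=2^kn_0$ the closed $2r_n$-neighborhood of
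$$
\overline{J(f^n(z_1))}\cup\overline{J(f^n(z_2))}
$$
contains $f^n(K')$, and so has measure at least $\nu(K')$. Therefore some Hausdorff limit $H$ of sets $\overline{J(w_k)}$ has $\nu(H)>0$. Take a two-sided point of a block contained in $H$. For large $k$ a compact subarc of $J(w_k)$ straddles it, which again contradicts Lemma~\ref{key}(ii).

\emph{Hence $\mu$ is non-atomic and has a positive exponent.} For almost every $(z,y)$, the curve $J(z)$ enters and leaves each sufficiently small rectangle around $y$ given by Lemma~\ref{katok}. It cannot meet the stable sides, since $z$ is not attracted to a periodic orbit. So it meets an unstable side, and $\nu$ is reached.
\end{proof}

Call a point $z$ of a block \emph{crossed} if, for every small $\eta>0$, some arc in $L\cap B(z,\eta)$ has points on both sides of $W^s_{\rm loc}(z)$.

\begin{lemma}\label{crossed}
If $\nu$ is reached, then $\nu$-almost every point is crossed.
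\end{lemma}

\begin{proof}
Fix a block $K$ of positive measure and a small $\eta>0$. Iterate the intersections of $W^s(z)$ with $W^u(p)$ until a late return of $z$ to $K$. This shows that, for $z$ in a subset of $K$ of positive measure, the unstable manifold of the orbit of $p$ meets $W^s_{\rm loc}(z)$ within $\eta/2$ of $z$. Cover that unstable manifold by countably many arcs of diameter less than $\eta/2$. One of them contains such an intersection point for a set of $z$ of positive measure. It has points on both sides of all the corresponding local stable manifolds, except possibly the two extreme ones. So the required arc exists for a positive measure subset of $K$. The same holds for each compact subset of $K$ of positive measure, and hence the arc exists almost everywhere in $K$.
\end{proof}

\section{Attractors with irrational rotation number}\label{irrational}

Assume throughout this section that $\rho$ is irrational and, for a contradiction, that a ray $R$ lands at a point $x\notin L$. Write $x_m=f^{-m}(x)$, and let $Y$ be the set of limit points of this sequence.

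\begin{lemma}\label{aperiodic}
The set $Y$ contains no periodic point.
\end{lemma}

\begin{proof}
Suppose that $p\in Y$ has period $q$, and put $F=f^{2q}$. The point $p$ is not a sink, since $x$ is not periodic. Replacing $x$ by some $x_i$, we may assume that $F^{-m}(x)$ accumulates at $p$. Since the rotation number of $F$ is irrational, there is $N$ such that no prime ends $e,F(e),\dots,F^N(e)$ occur around the circle in this order or its reverse.

Take $y=F^{-m}(x)$ very near $p$. Put $M=2N+4$ and define $\Gamma\colon[0,M]\to D$ by
$$
\Gamma(N+2+j+t)=F^j\big((1-t)y+tF(y)\big),\qquad 0\le t\le1,\quad -N-2\le j\le N+1.
$$
This path is disjoint from $R$, and it is simple. Indeed, in coordinates that diagonalize $DF(p)$, the vectors $DF^j(p)(F(y)-y)$ all lie in one closed quadrant, so a suitable linear function increases strictly along $\Gamma$. Since $\Gamma(i)\in\A$ for integers $i$, each crosscut in $\Gamma$ lies in some $\Gamma([i,i+1])$. We call $i$ its \emph{index}.

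\emph{Claim.} No arc $\beta$ from $\infty$ in $\Omega\setminus\Gamma$ lands at a point $\Gamma(t)$ with $N+1\le t\le N+3$.

Otherwise the arcs $F^j(\beta)$, $0\le j\le N$, avoid $\Gamma'=\Gamma([N,M])$ until they land on it. They land at the successive points $\Gamma(t+j)$, all on the same side. Modify them within $\Omega\setminus\Gamma'$, away from their landing points, so that they meet only at $\infty$. Their cyclic order at $\infty$ is then $0,1,\dots,N$ or its reverse. If $\Gamma(t)\in\A$, they are rays with prime ends $e,F(e),\dots,F^N(e)$, contrary to the choice of $N$. If $\Gamma(t)$ lies on a crosscut $c$, continue $\beta$ through $U(c)$ to a ray, and continue the other arcs by its images. The crosscuts $F^j(c)$ are exposed in $\Gamma'$, so they hide disjoint regions, and we get the same contradiction. This proves the Claim.

Thus an exposed crosscut of $\Gamma$ is either \emph{early}, with index at most $N$, or \emph{late}, with index at least $N+3$. Let $c$ be late. If $F^{-1}(c)$ is exposed, then it is late too. If not, it is hidden by an exposed crosscut $c'$. The index of $c'$ is $M-1$, since otherwise $F(c')$ would be a crosscut of $\Gamma$ hiding $c$. So the union $U$ of the regions hidden by late crosscuts satisfies $F^{-1}(U)\subseteq U$. By \eqref{area} it is empty.

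All exposed crosscuts are therefore early, and their images are crosscuts of $\Gamma$. Hence the union $W$ of all the sets $c\cup U(c)$, with $c$ a crosscut of $\Gamma$, satisfies $F(W)\subseteq W$. The ray $R$ avoids $W$, and so $F^{-m}(R)$ avoids $W\supseteq\Gamma\cap\Omega$. But it lands at $y=\Gamma(N+2)$, contradicting the Claim.
\end{proof}

\begin{lemma}\label{allneutral}
Every ergodic measure on $Y$ is neutral.
\end{lemma}

\begin{proof}
Such a measure is non-atomic by Lemma~\ref{aperiodic}. If it had a positive exponent, then infinitely many $x_m$ would lie in a rectangle $Q\subset D$ from Lemma~\ref{katok}. We use an area argument familiar from the study of H\'enon attractors \cite{BC}. Since $x\in f^m(Q)$ and $|f^m(Q)|\to0$, the distance from $x$ to $f^m(\partial Q)$ tends to zero along these $m$. The images of the unstable sides lie in $L$, and those of the stable sides converge to periodic orbits. Thus $x\in L$, a contradiction.
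\end{proof}

\begin{lemma}\label{allreached}
Every ergodic measure $\nu$ on $Y$ is reached.
\end{lemma}

\begin{proof}
\emph{Step 1: cuts.} By Lemma~\ref{hair} we may assume that both branches of almost every $W^s(z)$ have points outside $\A$. By forward iteration, there is a block $K$ of positive measure on which such points occur in both halves of $W^s_{\rm loc}(z)$. Take $z_0$ in the support of $\nu|_K$. Choose a smooth disc $D'\subseteq D$ containing $\A$, with $f(D')\subset\inter D'$, that omits these two points of $W^s_{\rm loc}(z_0)$ and has boundary transverse to this arc. A small perturbation of $f^n(D)$, with $n$ large, will do.

Restrict $K$ to a small neighborhood of $z_0$. For $z\in K$ let $\gamma(z)$ be the component of $W^s_{\rm loc}(z)\cap D'$ that contains $z$. We call these arcs \emph{cuts}. They vary continuously and are linearly ordered, and each divides $D'$ into a left part $D^-(z)$ and a right part $D^+(z)$. A \emph{band} is the closed region between two cuts. From now on we use only cuts through points of $K$ that are two-sided and generic for $\nu$.

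\emph{Step 2: angles.} The map on prime ends is monotonically semiconjugate to the rotation by $\rho$. Let $\theta_m=\theta_0-m\rho$ be the angle corresponding to the ray $f^{-m}(R)$. Lift $\nu$ to a measure $\hat\nu$, ergodic for $(y,\theta)\mapsto(f(y),\theta+\rho)$, on the limit set of the sequence $(x_m,\theta_m)$. Its second marginal is Lebesgue measure. By ergodicity, $\hat\nu$ is a limit of uniform distributions on longer and longer segments of this sequence. Let $S$ be its support.

Fix a cut $\gamma(z)$, and call $m$ exceptional if $f^{-m}(R)$ meets $\gamma(z)$. The arcs $f^m(\gamma(z))$ shrink and $R\cap\A=\{x\}$, so $f^m(z)\to x$ along exceptional times. Since $x$ is not periodic, the gaps between these times tend to infinity.

For any other $m$, the part of $f^{-m}(R)$ from $x_m$ to its first point on $\partial D'$ lies in $D^+(z)$ or in $D^-(z)$. Two such arcs on the same side can be joined along $\partial D'$ on that side. Hence two prime ends of one kind cannot be linked with two of the other kind. So the circle is the union of two closed arcs $\Theta^\pm(z)$, with disjoint interiors, such that $x_m\in D^\pm(z)$ implies $\theta_m\in\Theta^\pm(z)$ for non-exceptional $m$. The relatively open sets $D^\mp(z)\times\inter\Theta^\pm(z)$ therefore have $\hat\nu$-measure zero. In other words,
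\begin{equation}\label{code}
(y,\theta)\in S\ \text{ and }\ \theta\in\inter\Theta^\pm(z)\qquad\text{imply that}\qquad y\in D^\pm(z)\cup\gamma(z).
\end{equation}
Since $\nu(\gamma(z))=0$, the arc $\Theta^\pm(z)$ has length $\nu(D^\pm(z))>0$, and the arcs $\Theta^+(z)$ decrease as the cut moves to the right.

We use this as follows. Let $(y,\theta),(y',\theta')\in S$, where $y$ and $y'$ lie on cuts $\gamma$ and $\gamma'$. Suppose that some rotation takes $\theta$ into $\inter\Theta^-(z_1)$ and $\theta'$ into $\inter\Theta^+(z_2)$. Then there is $n\ge1$ with
\begin{equation}\label{split}
f^n(\gamma)\subset D^-(z_1)\qquad\text{and}\qquad f^n(\gamma')\subset D^+(z_2).
\end{equation}
Indeed, the rotation by $n\rho$ has the stated property for a set of $n$ of positive density. On the other hand, $f^n(\gamma)$ and $f^n(\gamma')$ are shrinking arcs through generic orbits, so they meet $\gamma(z_1)\cup\gamma(z_2)$ only for a set of $n$ of density zero. Now apply \eqref{code}.

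\emph{Step 3: a horseshoe.} Any two distinct angles can be rotated into $\inter\Theta^-(z_1)$ and $\inter\Theta^+(z_1)$ respectively. Taking $\gamma=\gamma'$ and $z_1=z_2$ in \eqref{split}, we see that all points of $S$ over a cut have the same angle. By compactness, the angles of all points of $S$ over a thin band $B$ around a given cut lie in an arbitrarily short arc.

Let $B$ have left side $\gamma(z_1)$ and right side $\gamma(z_2)$. The lengths of $\Theta^-(z_1)$ and $\Theta^+(z_2)$ stay bounded below as $B$ becomes thin. By \eqref{code}, each angle in the two gaps between these arcs belongs to a point of $S$ over $B$. When $B$ is thin, one of the gaps must therefore be empty. Thus $\Theta^-(z_1)$ and $\Theta^+(z_2)$ have a common endpoint, and any two distinct angles over $B$ can be rotated to opposite sides of it. By \eqref{split}, any two cuts in $B$ with distinct angles are sent to opposite sides of $B$ by some iterate.

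Each single angle has measure zero. So we can choose disjoint bands $B_1,B_2\subset B$, each bounded by two cuts with distinct angles, and a band $B_0$ strictly between them with $\nu(K\cap B_0)>0$. For $i=1,2$ there is $n_i$ such that $f^{n_i}$ maps every path across $B_i$ to a path containing subpaths across $B_1$ and across $B_2$. By passing through the other band, we see that $F=f^{n_1+n_2}$ has this property for both values of $i$. Consequently the set
$$
\{y:\ F^k(y)\in B_1\cup B_2\ \text{for all}\ k\ge0\}
$$
factors onto the full one-sided shift on two symbols. It carries an $F$-ergodic measure $\mu$ that projects to the uniform Bernoulli measure. This measure is non-atomic, and by Ruelle's inequality it has a positive exponent.

For $\mu$-almost every $y$, the curve $W^s(y)$ leaves the small rectangles of Lemma~\ref{katok} through their unstable sides. Hence some compact arc $J$ in the unstable manifold of a periodic saddle meets $W^s(y)$ for a set of $y$ of positive $\mu$-measure. Two of these points have itineraries that differ infinitely often. So for some large $k$ the arc $F^k(J)$ passes very near both $B_1$ and $B_2$. It then meets every cut in $B_0$, and $\nu$ is reached.
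\end{proof}

It remains to pass from the measures on $Y$ to the point $x$. All these measures have top exponent zero. The semi-uniform subadditive ergodic theorem \cite{SS}, applied on the closure of the backward orbit, therefore gives $C\ge1$ such that
\begin{equation}\label{subexp}
\|Df^k(x_m)\|\le Ce^{\eps k}\qquad\text{for}\qquad0\le k\le m.
\end{equation}
For $H\le m$, call $y=x_m$ \emph{$H$-good} if there is a unit vector $v$ such that
\begin{equation}\label{good}
P_k:=\frac{\det Df^k(y)}{|Df^k(y)v|}\ge e^{-k/20}\qquad\text{for}\qquad0\le k\le H.
\end{equation}
Good points have finite-time stable manifolds of uniform size; compare \cite[Section 2]{CP}. The proof of the next lemma is in Appendix A.

\begin{lemma}\label{curve}
There is $\delta_0>0$, independent of $y$ and $H$, such that every $H$-good point $y$ lies on a $2$-Lipschitz curve $\sigma\colon[-\delta_0,\delta_0]\to D$ with $(\sigma(t)-y)\cdot v=t$ and
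$$
|f^k(\sigma(t))-f^k(y)|\le2|t|e^{-k/2}\qquad\text{for}\qquad0\le k\le H.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
Accessible points are dense in $\A$. By Proposition~\ref{ratprop}, it is enough to contradict the standing assumption of this section.

Let $Z$ be the set of limits of $H_i$-good points, with $H_i\to\infty$, whose curves $\sigma_i$ do not meet $L$. It is closed, and it contains no crossed point $z$. To see this, pass to a subsequence along which the $\sigma_i$ converge to a curve through $z$. The limit is injective and satisfies the estimate of Lemma~\ref{curve} for all $k$. By \eqref{chart2}, for small $|t|$ it parameterizes a neighborhood of $z$ in $W^s_{\rm loc}(z)$. A sufficiently small arc of $L$ with points on both sides of $W^s_{\rm loc}(z)$ then meets $\sigma_i$ for all large $i$.

By Lemmas~\ref{allreached} and~\ref{crossed}, the set $Z$ has measure zero for every ergodic measure on $Y$, and hence for every invariant measure on $Y$. The same lemmas show that $Y\cap L\neq\emptyset$.

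Let $\eta>0$ be small, and put $n=\lceil8\log(1/\eta)\rceil$. Suppose that $\zeta\in L$ and $|\zeta-x_m|\le\eta$. Taylor's formula and \eqref{subexp} give, by induction on $j\le\min(m,n)$,
\begin{equation}\label{taylor}
\big|f^j(\zeta)-x_{m-j}-Df^j(x_m)(\zeta-x_m)\big|\le C'e^{2\eps n}\eta^2\le\eta^{3/2}.
\end{equation}
In particular $\dist(x_{m-j},L)\le\eta^{1/2}$ for these $j$. We claim that if $m\ge n$ then
\begin{equation}\label{step}
\dist(x_{m-n},L)\le\eta.
\end{equation}

If $\|Df^n(x_m)\|\le1/2$, this follows from \eqref{taylor}. Otherwise let $v$ be a unit vector most contracted by $Df^n(x_m)$, and define $P_k$ as in \eqref{good} with $y=x_m$. Then $P_n=\|Df^n(x_m)\|>1/2$, while $P_j/P_k\le Ce^{\eps(j-k)}$ for $k\le j$. The numbers
$$
\ell_k=\min_{k\le j\le n}\big(\log P_j+j/20\big)
$$
therefore satisfy $\ell_0\le0$ and $\ell_{\lceil n/2\rceil}\ge n/50-\log2C$. If $\ell_{k+1}>\ell_k$, then the minimum defining $\ell_k$ is attained at $j=k$. In that case $x_{m-k}$ is $(n-k)$-good, and $\ell_{k+1}-\ell_k\le1+\log C$. So at least $cn$ of the points $x_{m-k}$ with $k<n/2$ are $(n-k)$-good, where $c>0$ is a constant.

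If $n$ is large enough, independently of $m$, the curve through one of these points meets $L$. For otherwise the uniform distributions on a sequence of such orbit segments would converge to an invariant measure on $Y$ giving positive mass to $Z$. Since $L$ is invariant, Lemma~\ref{curve} now gives $\dist(x_{m-n},L)\le2\delta_0e^{-n/4}\le\eta$. This proves \eqref{step}.

Since $Y$ meets $L$, some $x_m$ lies within $\eta$ of $L$. Apply \eqref{step} until fewer than $n$ steps remain, and then use \eqref{taylor}. We obtain $\dist(x,L)\le\eta^{1/2}$. As $\eta$ is arbitrary, $x\in L$, which is the desired contradiction.
\end{proof}

\section{Continuity of pullback and uniform attractors}\label{cont}

We return to a general $f$ satisfying (D1) and (D2), and add the assumption
\begin{itemize}
\item[(D3)] the fixed points in $D$ of each iterate of $f$ are isolated.
\end{itemize}
Each half-axis in \eqref{model} is then either repelling or attracting. We call $p$ a \emph{saddle-node} if there is one of each kind. A saddle-node of period $q$ has $1$ as an eigenvalue of $Df^q(p)$. If all periodic points are hyperbolic, then (D3) holds and there are no saddle-nodes.

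For a sequence $g=(g_n)_{n\in\Z}$ of continuous maps $D\to D$, not necessarily injective, put $\|g-f\|=\sup_n\sup_D|g_n-f|$. Its pullback attractor is
$$
\A_g(n)=\bigcap_{m<n}g_{n-1}\circ\dots\circ g_m(D).
$$
When $g$ is a single map we write $\A_g$.

\begin{theorem}\label{robust}
Suppose that $f$ satisfies {\rm(D1--D3)}.
\begin{itemize}
\item[\rm(i)] If $f$ has no saddle-node, then $\sup_n\Delta(\A_g(n),\A)\to0$ as $\|g-f\|\to0$.
\item[\rm(ii)] In general, let $f_k\colon D\to D$ be continuous maps converging uniformly to $f$. If, for each $q$, every saddle-node of period $q$ is a limit of fixed points of $f_k^q$, then $\Delta(\A_{f_k},\A)\to0$.
\end{itemize}
\end{theorem}

\begin{proof}
We treat the two parts together, writing $g=f_k$ in (ii). For fixed $N$, the set $\A_g(n)$ lies in $g_{n-1}\circ\dots\circ g_{n-N}(D)$, which approaches $f^N(D)$ uniformly in $n$. This gives upper semicontinuity.

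For lower semicontinuity it suffices, by compactness, to prove that
\begin{equation}\label{lsc}
\sup_n\dist(y,\A_g(n))\to0
\end{equation}
for each $y\in\A$. Since $g_n(\A_g(n))\subseteq\A_g(n+1)$, the set of $y$ that satisfy \eqref{lsc} is closed and forward invariant. By Theorem~\ref{main}, we need only consider attracting periodic points, and points of a repelling half-axis near a periodic point. Let $p$ be the periodic point and $q$ its period. Write $G$ for any composition of $2q$ consecutive maps $g_j$; it is uniformly close to $F=f^{2q}$.

If $p$ is attracting, it has arbitrarily small compact neighborhoods that $F$ maps into their interiors. Once $\|g-f\|$ is small, every $G$ maps such a neighborhood into itself, so it meets every $\A_g(n)$.

Now let $y=(u^+,0)$, with $u^+>0$, lie on a repelling half-axis. Put $N=[u^-,u^+]\times[-h,h]$, where $u^-<0$ and $h$ is arbitrarily small. Once $\|g-f\|$ is small, every $G$ maps $N$ into $|s|<h$ and the right side of $N$ into $u>u^+$. If the other half-axis is repelling, then $G$ maps the left side into $u<u^-$. So the image of a path in $N$ joining the vertical sides contains another such path. If instead $p$ is a saddle-node, then $G$ maps $N$ into $u>u^-$ and, by the hypothesis of (ii), has a fixed point in $\inter N$. So the image of a path in $N$ from this fixed point to the right side contains another such path. In both cases every composition of maps $G$ sends some point of $D$ to the right side of $N$. Hence that side meets $\A_g(n)$, and \eqref{lsc} follows.
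\end{proof}

Let $\Lambda\subseteq\R^d$ be open. We call a subset of $\Lambda$ \emph{thin} if it is contained in countably many analytic submanifolds of dimension less than $d$. A thin set has Lebesgue measure zero and Hausdorff dimension at most $d-1$. If $d=1$ it is countable.

\begin{theorem}\label{analytic}
Suppose that $f_\lambda(x)$ is real analytic in $(\lambda,x)$ on a neighborhood of $\Lambda\times D$, and that each $f_\lambda$ satisfies {\rm(D1)} and {\rm(D2)}. Then its attractor $\A_\lambda$ is continuous in $\lambda$ at every point outside a thin set.
\end{theorem}

\begin{proof}
We first check (D3). At a non-isolated fixed point of $F=f_\lambda^q$, the matrix $DF-I$ has rank one, since $|\det DF|<1$. The nearby fixed points are therefore the zeros of an analytic function on an analytic arc, and so they fill this arc. Thus the non-isolated fixed points form a compact one-dimensional manifold without boundary. If it were non-empty it would contain a Jordan curve, whose interior would be an invariant open subset of $\A$. This is impossible because $\A$ has zero area.

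Next consider the analytic set $\{(\lambda,x)\in\Lambda\times\inter D:\ f_\lambda^q(x)=x\}$. It is a countable union of analytic manifolds on each of which the projection to $\Lambda$ has constant rank. By (D3) the projection is an immersion on each of them. The images of the manifolds of dimension less than $d$, taken over all $q$, form a thin set. If $\lambda_0$ lies outside it, then for each fixed point $p$ of $f_{\lambda_0}^q$ the pair $(\lambda_0,p)$ lies on a manifold that projects locally diffeomorphically to $\Lambda$. So $p$ continues to all nearby parameters, and Theorem~\ref{robust}(ii) applies.
\end{proof}

We now turn to differential equations $\dot x=X_\lambda(t,x)$ in $\R^2$, with solution operators $S_\lambda(t,s)$. As in \cite{HOR2}, the pullback attractor $\A_\lambda(\cdot)$ is the minimal invariant family of compact sets that attracts bounded sets as $s\to-\infty$. The uniform attractor $\AA_\lambda$ is the minimal compact set that attracts bounded sets as $t-s\to\infty$, uniformly in $s$. Suppose that
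\begin{itemize}
\item[(O1)] $X_\lambda(t,x)$ is real analytic in $(\lambda,t,x)$ and $1$-periodic in $t$;
\item[(O2)] ${\rm div}_x\,X_\lambda<0$; and
\item[(O3)] solutions exist for all later times and, for $\lambda$ in any compact set, a single compact set $B$ absorbs each bounded set in a time independent of $\lambda$ and $s$.
\end{itemize}

\begin{theorem}\label{ode}
Under assumptions {\rm(O1--O3)}, for every $\lambda_0$ outside a thin subset of $\Lambda$,
$$
\sup_{t\in\R}\Delta\big(\A_\lambda(t),\A_{\lambda_0}(t)\big)\to0\qquad\text{and}\qquad\Delta(\AA_\lambda,\AA_{\lambda_0})\to0\qquad\text{as}\qquad\lambda\to\lambda_0.
$$
The same holds at every $\lambda_0$ for which the period map $S_{\lambda_0}(1,0)$ has no saddle-node.
\end{theorem}

\begin{proof}
The statement is local in $\lambda$, so we may fix $B$. Take a round disc $D$ with $B\subset\inter D$, and an integer $N$ such that $f_\lambda=S_\lambda(N,0)$ maps $D$ into $B$. By Liouville's formula $f_\lambda$ satisfies (D1) and (D2), and its attractor is $\A_\lambda(0)$. Theorems~\ref{analytic} and~\ref{robust}(i) give the continuity of $\A_\lambda(0)$ at the stated parameters. The rest follows because $\A_\lambda(t)$ is $1$-periodic, $\A_\lambda(t)=S_\lambda(t,0)\A_\lambda(0)$ for $0\le t\le1$, and $\AA_\lambda=\bigcup_{0\le t\le1}\A_\lambda(t)$.
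\end{proof}

We make three remarks. First, in the absence of saddle-nodes, Theorem~\ref{robust}(i) also covers perturbations outside the family, such as small aperiodic forces and convergent numerical approximations of the period map on $D$.

Second, saddle-nodes do cause collapse. The system
$$
\dot x=-x\big((x-1)^2+\lambda\big),\qquad\dot y=-2y,\qquad|\lambda|<1,
$$
satisfies (O1--O3). Its attractor is $[0,1]\times\{0\}$ for $\lambda=0$ and the origin for $\lambda>0$.

Third, area contraction cannot be omitted. In polar coordinates, consider the time-one map of $\dot r=-r((1-r^2)^2+\lambda)$, $\dot\theta=1$. For $\lambda=0$ its only periodic point is a hyperbolic sink, but its attractor is the unit disc. For $\lambda>0$ the attractor is the origin.

\section{Applications}\label{apps}

\subsection{The forced Duffing equation}

Consider
\begin{equation}\label{duffing}
\ddot x+\delta\dot x+\alpha x+x^3=\gamma\cos\omega t,\qquad\alpha,\gamma\in\R,\quad\delta,\omega>0.
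\end{equation}

\begin{corollary}
For all parameter values, the global attractor of the period map of \eqref{duffing} is the closure of the union of the unstable sets of its periodic points. The uniform attractor, and the pullback attractor at every time, are continuous in $(\alpha,\gamma,\delta,\omega)$ outside a thin set. If any three of the parameters are fixed, then the attractors are continuous in the fourth outside a countable set.
\end{corollary}

\begin{proof}
With $y=\dot x$, the divergence is $-\delta$. The function
$$
V=\tfrac12y^2+\tfrac\delta2xy+\tfrac12\big(\alpha+\tfrac{\delta^2}2\big)x^2+\tfrac14x^4
$$
tends to infinity with $|(x,y)|$ and satisfies
$$
\dot V=-\tfrac\delta2(y^2+\alpha x^2+x^4)+\gamma\big(y+\tfrac\delta2x\big)\cos\omega t\le-c_1V+c_2,
$$
with positive constants that are locally uniform in the parameters. So (O1--O3) hold in the time variable $\tau=\omega t/2\pi$, and Theorems~\ref{main} and~\ref{ode} apply. The pullback attractor is continuous in $\tau$, so we may return to the original time.
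\end{proof}

\subsection{The H\'enon map}

The map $f_{a,b}(x,y)=(1-ax^2+y,\,bx)$ has Jacobian $-b$. Theorems~\ref{main} and~\ref{analytic} give the following at once.

\begin{corollary}
Let $D$ be a closed topological disc, and let $\Lambda$ be the open set of $(a,b)$ for which $0<|b|<1$ and $f_{a,b}(D)\subset\inter D$. For every $(a,b)\in\Lambda$, the attractor in $D$ is the closure of the union of the unstable sets of its periodic points. It is continuous in $(a,b)$ outside a thin set and, for fixed $b$, continuous in $a$ outside a countable set.
\end{corollary}

This includes a neighborhood of the classical values $(1.4,0.3)$, with $D$ the trapping quadrilateral of H\'enon \cite{He}.

\subsection{A family that is discontinuous almost everywhere}

Analytic dependence on the parameter is not enough for almost everywhere continuity in higher dimensions. Let $\omega=(1,\sqrt2)$ and $h(\theta)=\sum_{k\in\Z^2}e^{-|k|}e^{ik\cdot\theta}$. For $\theta\in(\R/2\pi\Z)^2$, $z$ in the Riemann sphere and $r\in\R$, consider
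\begin{equation}\label{example}
\dot\theta=\omega,\qquad\dot z=i\lambda z+h(\theta),\qquad\dot r=\frac r{1+|z|^2}-r^3.
\end{equation}
This is an analytic family of vector fields, and its global attractors $\A_\lambda$ lie in $|r|\le1$. By \cite{HOR1} they are continuous at a residual set of $\lambda\in\R$.

\begin{proposition}
The global attractor of \eqref{example} is discontinuous at almost every $\lambda$.
\end{proposition}

\begin{proof}
The attractor consists of the points with bounded backward orbits. Write $a=(1+|z|^2)^{-1}$.

Suppose that $\lambda=k\cdot\omega$ for some $k\in\Z^2$. Then $e^{-i\lambda t}h(\theta(t))$ has non-zero mean, so either $z\equiv\infty$ or $|z(t)|$ grows linearly in $|t|$. Thus $a$ is integrable along every orbit. If $r\ne0$, then
$$
\frac{\rm d}{{\rm d}t}\Big(r^{-2}e^{2\int_0^ta}\Big)=2e^{2\int_0^ta}
$$
is bounded below by a positive constant, and $r$ blows up in backward time. Hence $\A_\lambda=\{r=0\}$ for this dense set of parameters.

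For almost every $\lambda$, on the other hand, there is $c>0$ with $|k\cdot\omega-\lambda|\ge c(1+|k|)^{-3}$ for all $k$. The equation for $z$ then has a bounded quasi-periodic solution, along which $a\ge a_0>0$. Over this solution, every initial value with $0<r^2<a_0$ has a bounded backward orbit. So $\A_\lambda$ contains points with $r\neq0$, and the attractor is discontinuous at $\lambda$.
\end{proof}

Adding a variable with $\dot y=-Ky$, for large $K$, makes this example volume-contracting as well. Our proof of Theorem~\ref{main} uses planar topology throughout. It does not decide whether the attractors of the Lorenz and Navier--Stokes equations, the examples treated in \cite{HOR2}, are continuous at almost every parameter.

\section*{Appendix A}

This appendix proves Lemma~\ref{curve} by the Lyapunov--Perron method. Put $\kappa=1/20$. At $f^k(y)$ use positively oriented orthonormal coordinates $\zeta=(u,s)$, with the $s$-axis along $Df^k(y)v$. In these coordinates $f$ takes the form
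$$
u'=a_ku+R_k^1(\zeta),\qquad s'=c_ks+b_ku+R_k^2(\zeta).
$$
Here $b_k$ is bounded, $R_k(0)=0$ and $|DR_k(\zeta)|=O(|\zeta|)$, all uniformly. We have $P_k=a_0\cdots a_{k-1}$, and we put $Q_k=c_0\cdots c_{k-1}$. By \eqref{subexp} and \eqref{good}, $e^{-\kappa k}\le P_k\le Ce^{\eps k}$. Since $a_kc_k\le e^{-1}$, it follows that
$$
Q_k\le e^{-(1-\kappa)k}\qquad\text{and}\qquad Q_k/Q_j\le Ce^{-(k-j)+\eps j+\kappa k}\quad\text{for}\quad j\le k.
$$

Give sequences $\zeta=(\zeta_k)_{0\le k\le H}$ the norm $\|\zeta\|=\max_ke^{k/2}|\zeta_k|$. For $|t|\le\delta_0$ define $T_t\zeta=(\tilde u_k,\tilde s_k)$ by
$$
\tilde u_k=-\sum_{j=k}^{H-1}\frac{P_k}{P_{j+1}}R_j^1(\zeta_j),\qquad
\tilde s_k=Q_kt+\sum_{j=0}^{k-1}\frac{Q_k}{Q_{j+1}}\big(b_j\tilde u_j+R_j^2(\zeta_j)\big).
$$
A fixed point of $T_t$ is an orbit with $s_0=t$. Summing geometric series gives
$$
|\tilde u_k|\le C'\|\zeta\|^2e^{-(1-\kappa-\eps)k},\qquad|\tilde s_k-Q_kt|\le C'\|\zeta\|^2e^{-(1-2\kappa-2\eps)k},
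$$
where $C'$ depends only on $f$ and $C$. The same bounds hold for the components of $T_t\zeta-T_t\zeta'$, with $\|\zeta\|^2$ replaced by $(\|\zeta\|+\|\zeta'\|)\|\zeta-\zeta'\|$. Now $1-2\kappa-2\eps>1/2$. So for small $\delta_0$ the map $T_t$ sends the ball $\|\zeta\|\le2\delta_0$ into itself and is a contraction with constant $1/2$. Also $\|T_t\zeta-T_{t'}\zeta\|\le|t-t'|$. Its fixed point $\zeta(t)$ is therefore $2$-Lipschitz in $t$, with $\zeta(0)=0$. The curve $\sigma(t)$ with coordinates $\zeta_0(t)$ has the required properties.

\end{document}
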